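\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\MAJ}{MAJ}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\He}{He}
\newcommand{\I}{\mathbf{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{On the Sharp Constant in the Gotsman--Linial Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gotsman and Linial conjectured that a symmetric function has the largest influence among degree-$d$ polynomial threshold functions on $\{-1,1\}^n$. Kim, Maldonado and Wellens, and independently Chapman, found examples that beat it by a factor $1+\Theta_d(1/n)$. The best general upper bound, due to OpenAI, is $8d\sqrt n$, about ten times the conjectured value. We prove that for every fixed $d$ the maximum influence is $d\sqrt{2n/\pi}+O_d(n^{1/2-c_d})$, with $c_d>0$. Thus the symmetric function is optimal up to a factor $1+o(1)$. In particular, every quadratic threshold function, on any support graph, has influence at most $(1+o(1))\sqrt{8n/\pi}$, and this constant is best possible.
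\end{abstract}
\maketitle

\section{Introduction}

The \emph{influence}, or \emph{average sensitivity}, of $f:\{-1,1\}^n\to\{-1,1\}$ is
$$\I[f]:=\sum_{i=1}^n\Inf_i[f],\qquad \Inf_i[f]:=\Pr_x[f(x)\ne f(x^{\oplus i})],$$
where $x$ is uniform and $x^{\oplus i}$ is $x$ with its $i$th coordinate negated. Up to normalization, it is the number of edges of the cube on which $f$ changes sign. Upper bounds on it lead to Fourier concentration and to learning algorithms \cite{ABF}.

A \emph{degree-$d$ polynomial threshold function} (PTF) is a function $\sgn(p(x))$, where $p$ is a real multilinear polynomial of degree at most $d$ and $\sgn(0)=1$. For $d=2$ it is called a \emph{quadratic threshold function} (QTF). For $d=1$ the largest influence is that of majority, $\I[\MAJ_n]\sim\sqrt{2n/\pi}$ \cite{ON}. For general $d$, a polynomial in $x_1+\dots+x_n$ can change sign across the $d$ middle layers of edges. Each of these layers contributes $n2^{1-n}\binom{n-1}{s}$ for some $s=n/2+O(d)$. By Stirling's formula, the resulting PTF has influence
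\begin{equation}\label{igl}
\I_{GL}(n,d)=d\sqrt{2n/\pi}+O_d(n^{-1/2}).
\end{equation}

\begin{conj*}[Gotsman--Linial \cite{GL}]
Every degree-$d$ PTF $f$ on $n$ variables has $\I[f]\le\I_{GL}(n,d)$.
\end{conj*}

This is false. Kim, Maldonado and Wellens \cite{KMW} constructed QTFs with influence $(1+\frac1{8n}+O(n^{-2}))\I_{GL}(n,2)$ for odd $n$. Chapman \cite{Chapman} independently refuted the conjecture for almost all pairs $(n,d)$, by a factor of the same order when $d$ is fixed. He proposed a replacement.

\begin{conj*}[Chapman]
Every degree-$d$ PTF $f$ on $n$ variables has $\I[f]\le d\cdot\I[\MAJ_n]$.
\end{conj*}

The first nontrivial upper bounds for $d\ge2$ appeared in \cite{DRST,HKM}. Kane \cite{Kane} then found the correct power of $n$.

\begin{thm*}[Kane]
Every degree-$d$ PTF $f$ on $n>1$ variables satisfies
$$\I[f]\le\sqrt n\,(\log n)^{O(d\log d)}2^{O(d^2\log d)}.$$
\end{thm*}

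Kim, Maldonado and Wellens removed the logarithms for some QTFs. If the quadratic terms are supported on a graph $G=(V,E)$ with fractional chromatic number $\chi_f$, they proved $\I[f]\le\sqrt{\chi_f\,n}$ and $\I[f]\le(n+\sqrt{2|E|n})^{1/2}$. A September 2026 preprint of OpenAI \cite{OpenAI} removes the logarithms in general.

\begin{thm*}[OpenAI]
For $1\le d\le n$, every degree-$d$ PTF $f$ on $n$ variables satisfies $\I[f]\le8d\sqrt n$.
\end{thm*}

This leaves a factor of $8\sqrt{\pi/2}\approx10$ between the upper bound and the known examples. Can an asymmetric PTF beat the symmetric one by a constant factor? We show that for fixed $d$ it cannot.

\begin{thm}\label{main}
Let $d\ge1$ and $c_d=1/(7000(d+1)^2)$. Every degree-$d$ PTF $f$ on $n$ variables satisfies
$$\I[f]\le d\sqrt{2n/\pi}+O_d(n^{1/2-c_d}).$$
Consequently, the maximum influence of such a function is $(1+O_d(n^{-c_d}))\,\I_{GL}(n,d)$.
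\end{thm}

So both conjectures above hold up to a factor $1+o(1)$ for every fixed degree. For QTFs the bound is $(1+o(1))\sqrt{8n/\pi}$ with no condition on the support. Since $8/\pi<3$, for large $n$ it improves the two bounds of \cite{KMW} as soon as $\chi_f\ge3$ and $|E|\ge2n$, respectively.

The theorem also gives the sharp constant in a related problem. Grebennikov \cite{Greb}, presenting an argument found by GPT-6 Pro, bounds the influence of the zero set of a degree-$d$ polynomial by $(\sqrt{2\pi}+O(1/n))d\sqrt n$. He notes that this is within a factor of about $\pi/2$ of a symmetric example. For fixed $d$, that example has the right constant.

\begin{cor}\label{zeroset}
Let $p$ have degree at most $d$, and let $f$ equal $1$ where $p=0$ and $-1$ elsewhere. Then $\I[f]\le2d\sqrt{2n/\pi}+O_d(n^{1/2-c_{2d}})$, and the leading term is best possible.
\end{cor}

Our proof does not use \cite{OpenAI}. It builds on Kane's work in three ways. From \cite{Kane} we take the theorem above and the plan of regularizing, restricting to a block of variables and comparing with Gaussian inputs. From \cite{KaneStr} we take the idea of strong anticoncentration for a pair of polynomials. The constant itself comes from the Gaussian noise sensitivity bound of \cite{KaneGNS}.

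Kane's argument recurses on the blocks and loses a factor at each level. We restrict only once. Almost every restriction that matters turns out to be \emph{flat}, meaning close to $h(a\cdot x)$ for a univariate polynomial $h$. We bound the influence of a flat polynomial by a weighted count of the nearly real roots of $h$, using a version of Rolle's theorem on chains of the cube. Such roots may be multiple or non-real, so Gaussian noise sensitivity need not detect them. A slight dilation of the input separates them into real sign changes, which it does detect.

Section \ref{flat} treats flat polynomials. Section \ref{leading} proves Theorem \ref{main} and discusses what remains open. The appendices prove some auxiliary lemmas.

\section{Influence bounds for flat polynomials}\label{flat}

\subsection{Preliminaries}

Throughout, $d$ is fixed and $n$ is large in terms of $d$. The positive constants $C,c$, and those in $O(\cdot)$, depend only on $d$. Put $L=\log n$. We write $A\lesssim B$ or $A=\tilde O(B)$ if $|A|\le CL^CB$. An event is \emph{negligible} if its probability is $O(n^{-10})$. We fix the parameters
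$$\tau=n^{-1/4},\qquad\eps=\tau^{1/(12d+12)},\qquad\eta=\eps^{1/9},\qquad r=\eta^{1/(4d+4)}=n^{-1/(1728(d+1)^2)},$$
$$\lambda=\sqrt{1+r},\qquad K=\lfloor r^{-1/2}\rfloor,\qquad M=\lceil(1+r)\eps n/K\rceil,\qquad m=KM.$$
Note that $(1+r)\eps n\le m\le(1+2r)\eps n$, and that every positive power of $r$ is eventually smaller than every negative power of $L$.

We write $\|g\|$ and $\|g\|_\gamma$ for the $L^2$ norms under the uniform measure on the cube and the standard Gaussian measure. They agree when $g$ is multilinear. For such $g$, $D_ig$ is the $i$th partial derivative and $D_T=\prod_{i\in T}D_i$. The derivative in a direction $w$ is $\partial_w$. The standard normal density is $\phi$, and $\He_j$ is the monic Hermite polynomial of degree $j$. Roots are complex and counted with multiplicity.

For a set $G$ of coordinates, let $\I_G[f]=\sum_{i\in G}\Inf_i[f]$. This is the average influence of $f$ after the coordinates outside $G$ are fixed at random. We use the Hoeffding, Chernoff, Berry--Esseen and Gaussian Poincar\'e inequalities, together with the following results.

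\begin{fact}\label{facts}
Let $g$ be a nonzero polynomial of degree at most $d$, let $x$ be uniform on the cube, and let $Y,W$ be independent standard Gaussian vectors.
\begin{enumerate}
\item[(a)] (Kane's theorem.) If $g$ has $k\le n$ variables, then $\I[\sgn g]\lesssim\sqrt k$.
\item[(b)] (Hypercontractivity \cite[Chapters 9 and 11]{ABF}.) We have
$$\E g(x)^4\le9^d\|g\|^4,\qquad\Pr[|g(x)|>t\|g\|]\le Ce^{-ct^{2/d}},\qquad\Pr[|g(Y)|\ge\tfrac12\|g\|_\gamma]\ge c.$$
\item[(c)] (Carbery--Wright \cite{CW}.) $\Pr[|g(Y)|\le t\|g\|_\gamma]\le Ct^{1/d}$ for $t>0$.
\item[(d)] (Kane \cite{KaneGNS}.) For $0\le\theta\le\pi/2$,
$$\Pr[\sgn g(Y)\ne\sgn g(Y\cos\theta+W\sin\theta)]\le d\theta/\pi.$$
\item[(e)] (Regularity \cite[Section 2.4]{Kane}, refining \cite{DSTW}.) If $g$ is multilinear in $n$ variables, there is a decision tree of depth $\tilde O(1/\tau)$ with the following property. With probability at least $1-1/n$, the restriction $p$ of $g$ to a random leaf either satisfies $\max_i\|D_ip\|^2\le\tau\operatorname{Var}(p)$, or has constant sign on all but a $1/n$ fraction of its inputs.
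\end{enumerate}
\end{fact}

\begin{defn}
Let $h$ be a real univariate polynomial of degree at most $d$ with $\|h\|_\gamma=1$. A multilinear polynomial $q$ of degree at most $d$ in $m$ variables is \emph{flat with profile $h$} if there is a unit vector $a$ such that, writing $\ell(y)=a\cdot y$,
$$\max_i|a_i|\le\eta\qquad\text{and}\qquad\|q-h(\ell)\|_\gamma\le\eta.$$
\end{defn}

\begin{defn}
The \emph{root weight} of $h$ is
$$\Lambda(h)=\sum_{\zeta:\ h(\zeta)=0,\ |\operatorname{Im}\zeta|\le r}2\phi(\operatorname{Re}\zeta).$$
The \emph{dilated noise sensitivity} of $q$ is
$$\N(q)=\Pr[\sgn q(\lambda Y)\ne\sgn q(\lambda Y')],\qquad Y'=Y\cos r+W\sin r.$$
\end{defn}

For the rest of this section, $q$ is flat with profile $h=\sum_jc_j\He_j$. By negating and permuting coordinates, we assume $a_1\ge\dots\ge a_m\ge0$. By Berry--Esseen, the distribution function of $\ell$ on the cube is within $\eta$ of the normal one.

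We need two elementary facts about univariate polynomials. Both are proved in Appendix \ref{roots}.

\begin{lem}\label{size}
Let $u$ have degree at most $d$, and let $0<s\le1$. If $t\in[-3L,3L]$ is at distance at least $s$ from every root of $u$, then $|u(t)|\ge c(s/L)^d\|u\|_\gamma$.
\end{lem}

\begin{lem}\label{windows}
There are $\rho\in[cr,r]$ and at most $d$ pairs $(t_\nu,k_\nu)$, with $t_\nu\in[-2L,2L]$ and $k_\nu\in\{1,\dots,d\}$, such that:
\begin{enumerate}
\item[(a)] $\sum_\nu2k_\nu\phi(t_\nu)\le\Lambda(h)+Cr$;
\item[(b)] $|h(t)|\ge c(r/L)^d$ whenever $t\in[-L,L]$ and $|t-t_\nu|>2\rho$ for all $\nu$;
\item[(c)] $|h^{(k_\nu)}|\ge c(r/L)^d$ on $J_\nu:=[t_\nu-3\rho,t_\nu+3\rho]$, and $\|h^{(k)}\|_\gamma\ge r^{d+1}$ for all $k\le k_\nu$.
\end{enumerate}
\end{lem}

\subsection{Counting sign changes along chains}

We first transfer flatness to the cube and to derivatives. Write $a_T=\prod_{i\in T}a_i$.

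\begin{lem}\label{deriv}
There are numbers $\delta_T\ge0$ with $\sum_T\delta_T^2\le2^d\eta^2$ such that, whenever $|T|=k\le d$ and $a_T>0$,
$$\|a_T^{-1}D_Tq-h^{(k)}(\ell)\|\le C\eta+a_T^{-1}\delta_T.$$
In particular, $\|q-h(\ell)\|\le C\eta$.
\end{lem}

\begin{proof}
Let $e_j$ be the $j$th elementary symmetric polynomial. The Gaussian orthogonal projection of $h(\ell)$ onto the multilinear polynomials is
$$q_0=\sum_jc_j\,j!\,e_j(a_1x_1,\dots,a_mx_m).$$
Hence $\|q-q_0\|\le\eta$. Put $\delta_T=\|D_T(q-q_0)\|$. Each monomial survives at most $2^d$ of the operators $D_T$, which gives the bound on $\sum\delta_T^2$. Next,
$$a_T^{-1}D_Tq_0=\sum_{j\ge k}c_j\,j!\,e_{j-k}\big((a_ix_i)_{i\notin T}\big),\qquad h^{(k)}=\sum_{j\ge k}c_j\frac{j!}{(j-k)!}\He_{j-k}.$$
Let $P_s=\sum_{i\notin T}(a_ix_i)^s$. By the identity $\sum_je_jt^j=\exp(\sum_s(-1)^{s-1}P_st^s/s)$, the quantity $j!\,e_j$ is a fixed polynomial in $P_1,\dots,P_j$. It equals $\He_j(P_1)$ when $P_2=1$ and $P_3=P_4=\dots=0$. On the cube we have $|P_1-\ell|\le d\eta$, $|P_2-1|\le d\eta^2$, and $|P_s|\le\eta$ for $s\ge3$. Therefore $|j!\,e_j-\He_j(\ell)|\le C\eta(1+|\ell|)^d$ for $j\le d$. Since $|c_j|\le1$ and $\ell$ has bounded moments, the lemma follows.
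\end{proof}

A \emph{cell} is an injective affine image of $\{-1,1\}^k$, for some $k\le M$, inside $\{-1,1\}^m$. A degree-$d$ PTF restricts to a degree-$d$ PTF on each cell. The next lemma says that cells on which $\ell$ barely varies carry little influence.

\begin{lem}\label{thin}
Partition the cube into cells, on each of which $\ell$ has variance at most $\omega^2$. Let $Q$ be the cell of a uniform point. Let $g$ and a univariate $u$ be real polynomials of degree at most $d$ with $\|u\|_\gamma\ge r^{d+1}$ and $\|g-u(\ell)\|\le r^{2d+2}$. Then
$$\E\,\I[\sgn g|_Q]\lesssim(\omega+r)\sqrt M.$$
\end{lem}

\begin{proof}
Let $\ell_Q$ be the mean of $\ell$ on $Q$. By Hoeffding's inequality and Fact \ref{facts}(b), all but a negligible set of points $x\in Q$, for the random cell $Q$, satisfy
\begin{equation}\label{typical}
|\ell(x)|\le L,\qquad|\ell(x)-\ell_Q|\le L\omega,\qquad|g(x)-u(\ell(x))|\le L^dr^{2d+2}.
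\end{equation}
Call $Q$ critical if $\ell_Q$ is within $L\omega+r$ of the real part of a root of $u$. In that case (\ref{typical}) confines $\ell(x)$ to at most $d$ fixed intervals of length $4L\omega+2r$. By Berry--Esseen, $Q$ is critical with probability $\tilde O(\omega+r)$. Each critical cell has influence $\tilde O(\sqrt M)$, by Fact \ref{facts}(a).

Suppose $Q$ is not critical and $x\in Q$ satisfies (\ref{typical}). Then $u$ has no root between $\ell(x)$ and $\ell_Q$, and Lemma \ref{size} gives $|u(\ell(x))|\ge cr^{d+1}(r/L)^d>L^dr^{2d+2}$. So $\sgn g(x)=\sgn u(\ell_Q)$. The noncritical cells therefore contribute $O(Mn^{-10})$.
\end{proof}

\begin{prop}\label{chain}
$\I[\sgn q]\le\sqrt m\,\big(\Lambda(h)+\tilde O(r^{1/4})\big)$.
\end{prop}

\begin{proof}
Let $f=\sgn q$. Take $\rho,t_\nu,k_\nu,J_\nu$ from Lemma \ref{windows}, and let $f_\nu=\sgn(\ell-t_\nu)$. Split the coordinates into consecutive groups $G_1,\dots,G_K$ of size $M$. Put
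$$\alpha_b=\min_{i\in G_b}a_i,\qquad\omega_b=\sqrt M(\alpha_{b-1}-\alpha_b)\quad(b\ge2).$$
Then $\sum_{b\ge2}\omega_b\le\sqrt M\alpha_1\le1$. We will prove that for $G=G_b$ with $b\ge2$,
\begin{equation}\label{group}
\I_G[f]\le\Big(1+\frac{CL}K\Big)\sum_\nu k_\nu\I_G[f_\nu]+\tilde O\Big(\Big(\omega_b+\frac1K\Big)\sqrt M\Big).
\end{equation}

If $\alpha_b\sqrt M<1/K$, then $\ell$ has variance at most $(\omega_b+1/K)^2$ on each subcube whose free coordinates are $G$. Lemma \ref{thin}, with $g=q$ and $u=h$, gives (\ref{group}). So in Steps 1--4 assume $\alpha_b\ge1/(K\sqrt M)$.

\medskip\noindent\emph{Step 1: derivatives and chains.}
Choose distinct $j_1,\dots,j_d\in G$ uniformly at random, and put
$$g_0=q,\qquad g_k=a_{j_k}^{-1}D_{j_k}g_{k-1}.$$
Call $g_k$ \emph{accurate} if $\|g_k-h^{(k)}(\ell)\|\le r^{2d+2}$. Thus $g_0$ is accurate. By Lemma \ref{deriv},
$$\E\|g_k-h^{(k)}(\ell)\|^2\le C\eta^2+C(K^2M)^k\eta^2\Big/\binom Mk\le C\eta^2K^{2d}\le Cr^{7d+8}.$$
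By Markov's inequality, each $g_k$ is accurate with probability at least $1-r$.

Let $G'=G\setminus\{j_1,\dots,j_d\}$ and $M'=M-d$. We have $\I_G[f]\le\I_{G'}[f]+d$, and $d\le\sqrt M/K$, so it suffices to bound $\E\,\I_{G'}[f]$.

Fix the coordinates outside $G'$ uniformly at random. Start with all coordinates of $G'$ equal to $-1$, and raise them to $+1$ in a uniformly random order. This gives a chain of edges, or \emph{steps}, indexed by $s=0,\dots,M'-1$. Give step $s$ the weight
$$w_s=M'2^{1-M'}\binom{M'-1}s.$$
Step $s$ is uniform in its layer. Hence, for any set $\mathcal E$ of edges,
\begin{equation}\label{weights}
\E\sum_sw_s\mathbf 1[\text{step }s\text{ lies in }\mathcal E]=\sum_{i\in G'}\Pr_x\big[\{x,x^{\oplus i}\}\in\mathcal E\big].
\end{equation}
In particular, the expected weight of the steps on which a function changes sign is the $G'$-influence of its sign.

\medskip\noindent\emph{Step 2: windows.}
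Each step increases $\ell$ by at least $2/(K\sqrt M)$ and at most $2\eta<\rho$. The \emph{$\nu$th window} is the set of steps both of whose endpoints have $\ell\in J_\nu$. It consists of at most $3\sqrt M/K$ consecutive steps, because $\rho\le r\le K^{-2}$.

Consider a step in no window whose endpoints satisfy $|\ell|\le L$ and $|q-h(\ell)|\le L^dr^{2d+2}$. The interval of $\ell$-values it spans misses every $[t_\nu-2\rho,t_\nu+2\rho]$. By Lemma \ref{windows}(b), $f$ does not change on it. So by (\ref{weights}), the sign changes of $f$ outside the windows have expected weight $O(Mn^{-10})$.

The steps with $|s-M'/2|>L\sqrt M$ also have total weight $O(Mn^{-10})$. We may therefore discard any window that contains only such steps. A remaining window contains neither end step of the chain. It thus crosses $t_\nu$, and contains the unique step $s_\nu$ on which $f_\nu$ changes. On this window $w_{s+1}/w_s=1+O(L/\sqrt M)$, so its weights agree to within a factor $1+CL/K$.

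\medskip\noindent\emph{Step 3: Rolle's theorem.}
Let $k<d$ and $j=j_{k+1}$. A step in direction $i$ has one endpoint $v$ with $v_i\ne v_j$ and one endpoint $v'$ with $v'_i=v'_j$. Write $v^{(ij)}$ for $v$ with coordinates $i$ and $j$ swapped. Call the step \emph{$k$-bad} if $\sgn g_k(v)\ne\sgn g_k(v^{(ij)})$.

Suppose that $\sgn g_k$ changes on the step and that the step is not $k$-bad. We have $v=(v')^{\oplus i}$, $v^{(ij)}=(v')^{\oplus j}$ and $v'_i=v'_j$. So at $v'$, flipping $j$ moves in the same direction as flipping $i$ and has the same effect on $\sgn g_k$. It follows that $g_{k+1}(v')>0$ if $\sgn g_k$ rises on the step, and $g_{k+1}(v')<0$ if it falls.

Since $x_j$ is constant along the chain, $v'$ is either always the lower endpoint or always the upper one. Rises and falls of $\sgn g_k$ alternate. Hence two consecutive sign changes of $g_k$, neither on a $k$-bad step, force a sign change of $g_{k+1}$ between the two corresponding points $v'$. Different consecutive pairs give different sign changes.

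In a given window, let $N_k$ count the sign changes of $g_k$ and let $B_k$ count the $k$-bad steps. Each $k$-bad step spoils at most two consecutive pairs, so
$$N_k\le1+N_{k+1}+2B_k.$$
In the $\nu$th window this gives $N_0\le k_\nu+N_{k_\nu}+2\sum_{k<k_\nu}B_k$. By Step 2, the sign changes of $f$ in that window have weight at most
\begin{equation}\label{rolle}
\Big(1+\frac{CL}K\Big)k_\nu w_{s_\nu}+C\sum_{s\text{ in the window}}w_s\Big(\mathbf 1[\sgn g_{k_\nu}\text{ changes on }s]+\sum_{k<k_\nu}\mathbf 1[s\text{ is }k\text{-bad}]\Big).
\end{equation}

\medskip\noindent\emph{Step 4: the error terms.}
By (\ref{weights}), the first term of (\ref{rolle}) contributes at most $(1+CL/K)k_\nu\I_G[f_\nu]$ in expectation.

Suppose $g_{k_\nu}$ is accurate. By Lemma \ref{windows}(c), it can change sign inside the window only at a step with an endpoint where $|g_{k_\nu}-h^{(k_\nu)}(\ell)|>L^dr^{2d+2}$. Such points are negligible. If $g_{k_\nu}$ is not accurate, we use $\I_{G'}[\sgn g_{k_\nu}]\lesssim\sqrt M$. So the sign changes of $g_{k_\nu}$ contribute $\tilde O(r\sqrt M)$.

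Now let $k<k_\nu$ and condition on $j_1,\dots,j_k$. By (\ref{weights}), the expected weight of all $k$-bad steps is
\begin{equation}\label{swap}
2M'\Pr_{i,j,x}[\sgn g_k(x)\ne\sgn g_k(x^{(ij)})],
\end{equation}
where $i,j$ are uniform distinct elements of $G\setminus\{j_1,\dots,j_k\}$. Generate the pair by choosing a uniform maximum matching $\mathcal M$ of this set and then a uniform pair of $\mathcal M$. Note that $|\mathcal M|\ge M/3$.

The orbits of the cube under the swaps in $\mathcal M$ are cells. Indeed, each matched pair with $x_i\ne x_j$ gives one free variable $y$, through $(x_i,x_j)=(y,-y)$, and all other coordinates are frozen. On an orbit, $\ell$ has variance at most $\sum_{ij\in\mathcal M}(a_i-a_j)^2\le\omega_b^2$. If $Q$ is the orbit of $x$, then
$$\E\,\I[\sgn g_k|_Q]=\sum_{ij\in\mathcal M}\Pr_x[\sgn g_k(x)\ne\sgn g_k(x^{(ij)})].$$
So (\ref{swap}) is at most $6\,\E_{\mathcal M}\E\,\I[\sgn g_k|_Q]$. If $g_k$ is accurate, this is $\tilde O((\omega_b+r)\sqrt M)$, by Lemmas \ref{windows}(c) and \ref{thin}. Otherwise, which has probability at most $r$, it is $\tilde O(\sqrt M)$. Summing over $\nu$ proves (\ref{group}).

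\medskip\noindent\emph{Step 5: summing over the groups.}
Fact \ref{facts}(a) gives $\I_{G_1}[f]\lesssim\sqrt M$. Adding (\ref{group}) for $b\ge2$ yields
\begin{equation}\label{sum}
\I[f]\le\Big(1+\frac{CL}K\Big)\sum_\nu k_\nu\I[f_\nu]+\tilde O(\sqrt M).
\end{equation}
Let $\bar x=m^{-1/2}\sum_ix_i$. Since $f_\nu$ is monotone, $\I[f_\nu]=\E[f_\nu\sum_ix_i]$, and so
$$\frac{\I[f_\nu]}{2\sqrt m}=\E\big[\bar x\,\mathbf 1[\ell\ge t_\nu]\big]\le\E(\bar x-t_\nu)_++t_\nu\Pr[\ell\ge t_\nu].$$
If $\bar x$ and $\ell$ were standard normal, the right side would equal $\phi(t_\nu)$. Write $\E(\bar x-t_\nu)_+=\int_{t_\nu}^\infty\Pr[\bar x>t]\,dt$, and use Berry--Esseen for $t\le2L$ and Hoeffding beyond. This shows that the right side is $\phi(t_\nu)+O(L\eta)$. The proposition now follows from (\ref{sum}), Lemma \ref{windows}(a) and $\sqrt M\le Cr^{1/4}\sqrt m$.
\end{proof}

\subsection{Counting roots by dilation}

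Dilating a flat polynomial applies the backward heat flow to its profile. The next lemma is a stable form of the classical fact that this flow does not destroy real roots. It and the following pigeonhole lemma are proved in Appendix \ref{roots}. Here $D$ denotes univariate differentiation.

\begin{lem}\label{split}
For each $R\ge1$ there is $B=B(R)\ge R$, depending only on $R$ and $d$, with the following property. Let $P\ne0$ be a real polynomial of degree at most $d$, with at least $k\ge1$ roots in the rectangle $|\operatorname{Re}s|\le R$, $|\operatorname{Im}s|\le1/B$. Then there are $-B\le s_0<\dots<s_k\le B$ such that $e^{-D^2/2}P$ alternates in sign at these points and has no real zero within $1/B$ of any of them.
\end{lem}

\begin{lem}\label{cluster}
Let $\rho_0,\dots,\rho_{d^2}>0$ satisfy $\rho_{j+1}\ge2\rho_j$. Given at most $d$ complex numbers, there is $j<d^2$ for which they split into clusters of diameter at most $\rho_j$, at mutual distances greater than $\rho_{j+1}$.
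\end{lem}

\begin{prop}\label{dilate}
$\Lambda(h)\le\sqrt{2\pi}\,\N(q)/r+C\sqrt r$.
\end{prop}

\begin{proof}
Put $\sigma=\sqrt r$ and $\tilde h=e^{-rD^2/2}h$. Since $\He_j=e^{-D^2/2}t^j$, we have $\tilde h(\lambda t)=\sum_jc_j\lambda^j\He_j(t)$. Consider the operator that multiplies the $j$th Hermite component by $\lambda^j$. It sends $h(\ell)$ to $\tilde h(\lambda\ell)$. It sends $q$ to $q(\lambda\,\cdot)$, because $q$ is multilinear. Hence
$$\|q(\lambda\,\cdot)-\tilde h(\lambda\ell)\|_\gamma\le\lambda^d\eta,\qquad\|\tilde h(\lambda\ell)\|_\gamma\ge1.$$
Apply Chebyshev's inequality and Fact \ref{facts}(c) at the threshold $\sqrt\eta$. The two polynomials differ in sign with probability at most $C\eta^{1/(2d)}\le Cr^2$. So with $F=\sgn\tilde h$, $Z=\lambda\ell(Y)$ and $Z'=\lambda\ell(Y')$,
\begin{equation}\label{toF}
\N(q)\ge\Pr[F(Z)\ne F(Z')]-Cr^2.
\end{equation}

Define $R_0=1$ and $R_{j+1}=3B(R_j)$. Apply Lemma \ref{cluster}, with $\rho_j=R_j\sigma$, to the real parts of the roots counted by $\Lambda(h)$. For the resulting $j$, put $B=B(R_j)\le C$. Let the $\mu$th cluster have size $k_\mu$, and choose a member $t_\mu$ of it. The intervals $[t_\mu-B\sigma,t_\mu+B\sigma]$ are disjoint, and
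$$\Lambda(h)\le\sum_\mu2k_\mu\phi(t_\mu)+C\sigma.$$

Since $r/\sigma\le1/B$ for large $n$, Lemma \ref{split} applies to $P(s)=h(t_\mu+\sigma s)$. Here $(e^{-D^2/2}P)(s)=\tilde h(t_\mu+\sigma s)$. We obtain points $u_0<\dots<u_{k_\mu}$ in the $\mu$th interval at which $F$ alternates, with $F$ constant within $\sigma/B$ of each. For $|\delta|\le\sigma/B$,
$$\int_{u_{i-1}}^{u_i}\big(F(t+\delta/2)-F(t-\delta/2)\big)\,dt=\pm2\delta.$$
Thus the set of $t$ in the $\mu$th interval with $F(t+\delta/2)\ne F(t-\delta/2)$ has measure at least $k_\mu|\delta|$.

Now take $t=(Z+Z')/2$ and $\delta=Z'-Z$. These are independent centered Gaussians, with standard deviations $1+O(r)$ and $r(1+O(r))$. The density of $t$ is at least $\phi(t_\mu)-C\sigma$ on the $\mu$th interval. Also,
$$\E\big[|\delta|\,\mathbf 1[|\delta|\le\sigma/B]\big]\ge\E|\delta|-\frac B\sigma\E\delta^2\ge r\big(\sqrt{2/\pi}-C\sigma\big).$$
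Therefore $\Pr[F(Z)\ne F(Z')]\ge r(\Lambda(h)/\sqrt{2\pi}-C\sigma)$. Together with (\ref{toF}), this proves the proposition.
\end{proof}

\section{The Gotsman--Linial Conjecture to leading order}\label{leading}

\subsection{Random restrictions}

Let $p$ be a multilinear polynomial of degree at most $d$ in $n$ variables, with
\begin{equation}\label{regular}
\|p\|=1,\qquad\max_i\|D_ip\|^2\le\tau.
\end{equation}
Let $S$ contain each coordinate independently with probability $\eps$. Let $z$ be uniform on the cube and $X$ be standard Gaussian, all independent. Define the random restriction $q$ and its Gaussian counterpart $q^*$ by
$$q(y)=p(y_S,z_{S^c}),\qquad q^*(y)=p(\sqrt{1-\eps}\,X+\sqrt\eps\,y).$$
Then
\begin{equation}\label{restrict}
\I[\sgn p]=\eps^{-1}\,\E\,\I[\sgn q].
\end{equation}
By Chernoff's inequality, the event $|S|>m$ is negligible. When $|S|\le m$, we add dummy variables to view $q$ as a polynomial in exactly $m$ variables.

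The next two lemmas are versions of the invariance principle \cite{MOO,Mossel} and of Kane's strong anticoncentration \cite{KaneStr,Kane}. Appendix \ref{gauss} proves them in the form we need.

\begin{lem}\label{couple}
Let $\Gamma^1,\Gamma^2,\dots$ be at most $C$ fixed linear combinations of independent standard Gaussian vectors, independent of $S,z,X$. Suppose their coordinates have variances in $[1,C]$. Then the random vectors $(q(\Gamma^j))_j$ and $(q^*(\Gamma^j))_j$ can be coupled so that, with probability $1-O(\eps)$, corresponding entries differ by at most $\eps^{2d+1}$.
\end{lem}

\begin{lem}\label{strong}
Let $P_1,P_2$ have degree at most $d$, and let $X,W_1,W_2$ be independent standard Gaussian vectors. Let $\chi$ indicate that $\eps^d\le|P_j(X)|\le\eps^{-d}$ for $j=1,2$. Then
$$\E\Big[\chi\,\frac{|\partial_{W_1}P_1(X)|}{|P_1(X)|}\Big]\le CL,\qquad\E\Big[\chi\,\frac{|\det(\partial_{W_k}P_j(X))_{j,k\le2}|}{|P_1(X)P_2(X)|}\Big]\le CL^2.$$
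\end{lem}

Call $q$ \emph{active} if $\sum_i\|D_iq\|^2>L^{-2d}\|q\|^2$. If $q$ is not active, its variance is at most $L^{-2d}\|q\|^2$. By Fact \ref{facts}(b), its sign is then constant outside a negligible set, so $\I[\sgn q]=O(n^{-9})$.

\begin{prop}\label{typ}
Under (\ref{regular}):
\begin{enumerate}
\item[(a)] $q$ is active with probability $\tilde O(\sqrt\eps)$;
\item[(b)] the probability that $|S|\le m$, $q$ is active, and no positive multiple of $q$ is flat, is $\tilde O(\eps^{3/4})$;
\item[(c)] $\E\,\N(q)\le d\lambda r\sqrt\eps/\pi+C\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Take fresh independent standard Gaussian vectors $Y_1,Y_2,W_1,W_2$. Define
$$U_j=q(Y_j),\qquad V_{jk}=\partial_{W_k}q(Y_j),\qquad\Delta=V_{11}V_{22}-V_{12}V_{21},$$
and define $U_j^*,V_{jk}^*,\Delta^*$ in the same way from $q^*$. Let $\mathcal G$ be the event that
$$\eps^d\le|U_j^*|\le\eps^{-1/2}\quad\text{and}\quad|V_{jk}^*|\le\eps^{-1/2}\qquad\text{for all }j,k.$$
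By Fact \ref{facts}(c) and Chebyshev's inequality, $\Pr[\mathcal G]=1-O(\eps)$.

Condition on $Y_1,Y_2$, and apply Lemma \ref{strong} to $P_j(X)=p(\sqrt{1-\eps}X+\sqrt\eps Y_j)$. Since $V_{jk}^*=\sqrt{\eps/(1-\eps)}\,\partial_{W_k}P_j(X)$, we get
\begin{equation}\label{moments}
\E\big[\mathbf 1_{\mathcal G}\,|V_{11}^*/U_1^*|\big]\lesssim\sqrt\eps,\qquad\E\big[\mathbf 1_{\mathcal G}\,|\Delta^*/(U_1^*U_2^*)|\big]\lesssim\eps.
\end{equation}

By interpolation, $V_{jk}$ is a fixed linear combination of the values $q(Y_j+sW_k)$, $s=0,\dots,d$, and likewise for $V_{jk}^*$. So Lemma \ref{couple} couples the six quantities $U_j,V_{jk}$ with their starred versions to within $C\eps^{2d+1}$, with probability $1-O(\eps)$. When this succeeds and $\mathcal G$ holds, $|U_j|\ge|U_j^*|/2$ and
$$\Big|\frac{V_{11}}{U_1}\Big|\le2\Big|\frac{V_{11}^*}{U_1^*}\Big|+C\eps,\qquad\Big|\frac\Delta{U_1U_2}\Big|\le4\Big|\frac{\Delta^*}{U_1^*U_2^*}\Big|+C\sqrt\eps.$$
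Markov's inequality and (\ref{moments}) now give
\begin{gather}
\Pr[|V_{11}|>L^{-d-1}|U_1|]\lesssim\sqrt\eps,\label{e1}\\
\Pr[|\Delta|>\eps^{1/4}|U_1U_2|]\lesssim\eps^{3/4},\label{e2}\\
\Pr[|U_1|<\eps^d/2]\le C\eps.\label{e3}
\end{gather}

Condition on $q$. By Fact \ref{facts}(b) in degree $2d$, each of $|V_{11}|$ and $|\Delta|$ is at least half its $L^2$ norm with probability at least $c$. By Chebyshev's inequality, $|U_1|,|U_2|\le L^{1/4}\|q\|$ with probability $1-o(1)$. Moreover, $\|V_{11}\|_\gamma^2=\sum_i\|D_iq\|^2$. So for active $q$, the event in (\ref{e1}) has conditional probability at least $c/2$. This proves (a).

The same reasoning applied to (\ref{e2}), and Chebyshev's inequality applied to (\ref{e3}), show that with probability $1-\tilde O(\eps^{3/4})$,
\begin{equation}\label{good}
\|\Delta\|_\gamma\le L\eps^{1/4}\|q\|^2\qquad\text{and}\qquad\|q\|\ge\eps^d/4.
\end{equation}
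By Jensen's inequality and Fact \ref{facts}(b),
$$\E\sum_i\|D_iq\|^4\le9^d\sum_i\|D_ip\|^4\le9^dd\tau.$$
So $\max_i\|D_iq\|^2\le\tau^{1/4}=\eps^{3d+3}$ with probability $1-O(\sqrt\tau)$.

Suppose that this bound and (\ref{good}) hold, that $|S|\le m$, and that $q$ is active. Rescale so that $\|q\|=1$. Then $\|D_iq\|^2\le16\eps^{d+3}$ for every $i$. Let $\Sigma=\E[\nabla q(Y)\nabla q(Y)^{\mathsf T}]$, with top eigenvalue $\kappa$ and corresponding unit eigenvector $a$. Averaging first over $W_1,W_2$ and then over $Y_1,Y_2$ gives
$$\|\Delta\|_\gamma^2=2\big((\tr\Sigma)^2-\tr\Sigma^2\big)\ge2\tr\Sigma\,(\tr\Sigma-\kappa)\ge2(\tr\Sigma-\kappa)^2.$$
Hence $\tr\Sigma-\kappa\le L\eps^{1/4}$. The left side is the mean square of the component of $\nabla q$ orthogonal to $a$.

Put $\ell(y)=a\cdot y$ and $h_0(\ell)=\E[q\mid\ell]$, so that $h_0$ is a polynomial of degree at most $d$. The Gaussian Poincar\'e inequality in $a^\perp$ gives
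$$\|q-h_0(\ell)\|_\gamma\le L^{1/2}\eps^{1/8}\le\eta/2.$$
Since $q$ is active, $\tr\Sigma>L^{-2d}$, and so $\kappa\ge L^{-2d}/2$. Then $\kappa a_i^2\le\Sigma_{ii}\le16\eps^{d+3}$ implies $|a_i|\le\eta$. As $\|h_0\|_\gamma\ge1/2$, the polynomial $q/\|h_0\|_\gamma$ is flat. This proves (b).

For (c), apply Lemma \ref{couple} to the points $\lambda Y$ and $\lambda Y'$. The vectors
$$\sqrt{1-\eps}X+\sqrt\eps\lambda Y\qquad\text{and}\qquad\sqrt{1-\eps}X+\sqrt\eps\lambda Y'$$
have coordinate variance $v=1+\eps r$. Their correlation is $\cos\theta$, where $1-\cos\theta=\eps\lambda^2(1-\cos r)/v$. Thus
$$\sin(\theta/2)\le\lambda\sqrt\eps\sin(r/2)\le\sin(\lambda\sqrt\eps\,r/2),$$
so $\theta\le\lambda\sqrt\eps\,r$. By Fact \ref{facts}(d), $q^*(\lambda Y)$ and $q^*(\lambda Y')$ differ in sign with probability at most $d\lambda r\sqrt\eps/\pi$. Since $\|p(\sqrt v\,\cdot)\|_\gamma\ge1$, Fact \ref{facts}(c) shows that both exceed $\eps^d$ in absolute value with probability $1-O(\eps)$. In that case a successful coupling preserves both signs.
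\end{proof}

\subsection*{Proof of Theorem \ref{main}}

First suppose that $p$ satisfies (\ref{regular}). Inactive restrictions, and those with $|S|>m$, contribute $O(n^{-9})$ to $\E\,\I[\sgn q]$. If a positive multiple of $q$ is flat, Propositions \ref{chain} and \ref{dilate} give
$$\I[\sgn q]\le\sqrt m\,\big(\sqrt{2\pi}\,\N(q)/r+\tilde O(r^{1/4})\big).$$
For the other active restrictions we use Fact \ref{facts}(a). By Proposition \ref{typ},
\begin{align*}
\E\,\I[\sgn q]&\le\sqrt m\,\Big(d\lambda\sqrt{2\eps/\pi}+\tilde O\big(\eps/r+r^{1/4}\sqrt\eps+\eps^{3/4}\big)\Big)\\
&\le\eps\sqrt n\,\Big(d\sqrt{2/\pi}+\tilde O(r^{1/4})\Big),
\end{align*}
where we used $m\le(1+2r)\eps n$. Now (\ref{restrict}) yields
\begin{equation}\label{regbound}
\I[\sgn p]\le d\sqrt{2n/\pi}+\tilde O(r^{1/4}\sqrt n).
\end{equation}

For a general degree-$d$ PTF $f$, take the decision tree of Fact \ref{facts}(e). At any input, a sensitive coordinate is either queried or sensitive for the function at the leaf. So $\I[f]$ is at most the depth, $\tilde O(n^{1/4})$, plus the expected influence at a leaf. The exceptional leaves contribute at most $1$. A leaf of nearly constant sign has influence at most $2$. Every other leaf satisfies (\ref{regular}) after rescaling and adding dummy variables, so (\ref{regbound}) applies to it.

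Since $r^{1/4}=n^{-1/(6912(d+1)^2)}$, the total error is $O_d(n^{1/2-c_d})$. The matching lower bound is (\ref{igl}). \qed

\subsection*{Proof of Corollary \ref{zeroset}}

We have $f=\sgn(-p^2)$, so Theorem \ref{main} applies in degree $2d$. For sharpness, as in \cite{Greb}, let $p$ be a polynomial in $\sum_ix_i$ that vanishes on $d$ pairwise nonadjacent levels within $O(d)$ of the middle. Then $f$ changes on $2d$ layers of edges, each contributing $\sqrt{2n/\pi}+O_d(n^{-1/2})$. \qed

\subsection{Discussion}

Kim, Maldonado and Wellens ask how the maximum influence of a QTF grows as edges are added to its support. Theorem \ref{main} determines the total growth: from the empty graph to the complete graph, the maximum asymptotically doubles. It does not say which edges account for the increase.

The second-order term remains open. The examples of \cite{KMW,Chapman} exceed $\I_{GL}(n,d)$ by an amount of order $n^{-1/2}$, and Chapman's conjecture would make this the true order for fixed $d$. We prove only $O_d(n^{1/2-c_d})$. In particular, we do not settle his conjecture exactly, nor the original conjecture for $d=2$ and even $n$.

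Finally, our constants depend on $d$, in part through the compactness argument in Lemma \ref{split}. When $d$ grows with $n$ at a prescribed rate, Theorem \ref{main} does not replace the uniform bound of \cite{OpenAI}. It is natural to ask whether $\I[f]\le(1+o(1))\I_{GL}(n,d)$ throughout the range $d=o(\sqrt n)$.

\appendix

\section{Roots of univariate polynomials}\label{roots}

\begin{proof}[Proof of Lemma \ref{size}]
For each root $\zeta$ and each real $y$, we have $|y-\zeta|/|t-\zeta|\le1+|y-t|/s$. Hence $|u(y)|\le|u(t)|(1+|y-t|/s)^d$. Take the Gaussian $L^2$ norm in $y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cluster}]
There are fewer than $d^2$ pairwise distances, so some interval $(\rho_j,\rho_{j+1}]$ contains none of them. Since $\rho_{j+1}\ge2\rho_j$, being within distance $\rho_j$ is then an equivalence relation on the given numbers. Its classes are the clusters.
\end{proof}

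\begin{proof}[Proof of Lemma \ref{windows}]
Let $A\ge5$ be a large constant depending on $d$. Apply Lemma \ref{cluster} to the roots of $h$, with $\rho_j=A^{j-d^2}r$. We obtain clusters of diameter at most $\rho$, at mutual distances greater than $A\rho$, for some $\rho\in[cr,r]$.

Complex conjugation permutes the clusters. A cluster that it moves lies more than $A\rho/2$ from the real axis. A cluster that it fixes lies within $\rho/2$ of the axis. For each fixed cluster, let $k_\nu$ be its size and $t_\nu$ the real part of one member. All its members are within $3\rho/2$ of $t_\nu$, and all other roots are at least $(A-1)\rho$ from $t_\nu$. Keep only the pairs with $|t_\nu|\le2L$.

Part (a) holds because $\phi$ is Lipschitz. A point $t$ as in (b) is at least $\rho/2$ from every root, so (b) follows from Lemma \ref{size}.

For (c), factor
$$h(t_\nu+\rho s)=\beta P(s)Q(s).$$
Here $\beta$ is constant, $P$ is monic of degree $k_\nu$ with roots in $|s|\le3/2$, and $Q(s)=\prod_j(1-s/s_j)$ with all $|s_j|\ge A-1$. On $[-3,3]$ we have $|PQ|\le C$ and $(PQ)^{(k_\nu)}=k_\nu!+O(1/A)$, with constants independent of $A$. Choose $A$ so that this error is at most $1/2$. Lemma \ref{size} at $t_\nu+3\rho$ gives $|\beta|\ge c(r/L)^d$. Hence $|h^{(k_\nu)}|\ge|\beta|/2\ge c(r/L)^d$ on $J_\nu$.

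Finally, all norms on polynomials of degree at most $d$ are equivalent. So for $k\le k_\nu$ we have $|h^{(k_\nu)}(t_\nu)|\le CL^d\|h^{(k)}\|_\gamma$, which gives $\|h^{(k)}\|_\gamma\ge r^{d+1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{split}]
Suppose not. Then there are counterexamples $P_B$ with $B\to\infty$, all with the same $k$ and with $\|P_B\|_\gamma=1$. A subsequence converges to some $P\ne0$. By Hurwitz's theorem, $P$ has at least $k$ roots in $[-R,R]$. With $\tilde P=e^{-D^2/2}P$, we have
$$P(t)=\int\tilde P(s)\phi(s-t)\,ds=e^{-t^2/2}\int\tilde P(s)\phi(s)e^{st}\,ds.$$

By Laguerre's rule of signs \cite[Part V]{PS}, the last integral has no more real zeros, with multiplicity, than $\tilde P$ has sign changes. To see this, suppose that $\tilde P$ changes sign at $\xi$. The operator $e^{\xi t}\frac d{dt}e^{-\xi t}$ multiplies the integrand by $s-\xi$, which removes that sign change. By Rolle's theorem, it loses at most one zero. When no sign changes remain, the integral has no zeros.

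Thus $\tilde P$ is nonzero and alternating at some $k+1$ points. By continuity, these points satisfy the conclusion for $P_B$ when $B$ is large along the subsequence. This is a contradiction.
\end{proof}

\section{Gaussian analysis}\label{gauss}

\begin{proof}[Proof of Lemma \ref{couple}]
Put
$$\xi_i^j=\mathbf 1[i\notin S]\,z_i+\mathbf 1[i\in S]\,\Gamma_i^j,\qquad\hat\xi_i^j=\sqrt{1-\eps}\,X_i+\sqrt\eps\,\Gamma_i^j.$$
Then $q(\Gamma^j)=p(\xi^j)$ and $q^*(\Gamma^j)=p(\hat\xi^j)$. In each family, the vectors indexed by $i$ are independent and symmetric, with bounded fourth moments. The two families have the same covariances, namely $1-\eps+\eps\,\E[\Gamma_i^j\Gamma_i^{j'}]$.

Let $\Psi$ be a test function whose third derivatives are bounded by $H$. Replace the vectors $(\xi_i^j)_j$ by independent copies of $(\hat\xi_i^j)_j$, one $i$ at a time. Since $p$ is multilinear, the Taylor terms of order at most two cancel in expectation. The $i$th replacement changes $\E\Psi$ by at most $CH\sum_j\E|D_ip|^3$, where $D_ip$ is evaluated at the $j$th hybrid input.

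At such an input, $\E(D_ip)^4\le C\|D_ip\|^4$. Indeed, on expanding the fourth power, only monomials with even exponents survive, and each has expectation at most $C$. Fact \ref{facts}(b) then applies to the polynomial with the absolute values of the coefficients. So the total change is at most
$$CH\sum_i\|D_ip\|^3\le CH\sqrt\tau.$$

Now let $\Psi$ be $1$-Lipschitz, and mollify it at scale $s$. The two expectations differ by at most $Cs+Cs^{-2}\sqrt\tau$, which is $C\tau^{1/6}=C\eps^{2d+2}$ for $s=\tau^{1/6}$. By Kantorovich--Rubinstein duality, there is a coupling with expected distance at most $C\eps^{2d+2}$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{strong}]
Let $\psi(t)=|t|^{-1}\mathbf 1[\eps^d\le|t|\le\eps^{-d}]$, so that $\int\psi\le CL$. For $v$ on the unit sphere of $\R^3$, define
$$F_j(v)=P_j(v_1X+v_2W_1+v_3W_2).$$
The law of $(X,W_1,W_2)$ is invariant under orthogonal transformations of the triple. Hence the second expectation equals
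$$\frac1{4\pi}\,\E\int_{S^2}\psi(F_1)\psi(F_2)\,|\operatorname{Jac}(F_1,F_2)|.$$
By B\'ezout's theorem, each value of $(F_1,F_2)$ has at most $2d^2$ preimages on the sphere at which the Jacobian is nonzero. The area formula bounds the integral by $2d^2(\int\psi)^2\le CL^2$.

For the first expectation, put $F(\theta)=P_1(X\cos\theta+W_1\sin\theta)$. In the same way, the expectation is at most $\frac1{2\pi}\E\int_0^{2\pi}\psi(F)|F'|$. A nonconstant trigonometric polynomial of degree at most $d$ takes each value at most $2d$ times. So the integral is at most $2d\int\psi\le CL$.
\end{proof}

\end{document}
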